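# On Saturated Ideals of Huge Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cardinal $\kappa$ is generically $n$-huge by a poset $\mathbb P$ if $\mathbb P$ adds an elementary embedding $j$ of the universe with critical point $\kappa$ and with the closure property of an $n$-huge embedding. Saturated normal ideals give such embeddings, and $\kappa$ can be $\aleph_1$ or the continuum.

We show that a chain condition is enough to recover the genuine large cardinal. If $n\ge2$, $j(\kappa)$ is inaccessible and $\mathbb P$ is strongly $j(\kappa)$-c.c., then $\kappa$ is $n$-huge in an inner model. For $n=1$ the same holds if $\mathbb P$ is $\kappa$-c.c. The proof localizes an argument of Fuchino and Usuba about grounds.

It follows that, for each $n\ge2$, generic $n$-hugeness of $\aleph_1$ by the Levy collapse of an inaccessible target is equiconsistent with an $n$-huge cardinal. Likewise, a real-valued huge continuum with inaccessible target is equiconsistent with a huge cardinal. The case $n=1$ for successor cardinals remains open.

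**Contents**

1. Introduction
2. Generic $n$-hugeness and saturation
3. Local grounds
4. Local mantle of a generically $n$-huge cardinal
5. The inner model with an $n$-huge cardinal
6. Consistency strength of saturated ideals of huge type

*MSC2020:* 03E35, 03E45, 03E55, 03E65

## 1. Introduction

An ideal of $n$-huge type is a normal, fine, $\kappa$-complete ideal on the set on which the ultrafilter of an $n$-huge cardinal $\kappa$ concentrates. When the ideal is saturated, its quotient algebra adds an elementary embedding $j:V\to M$ with critical point $\kappa$ such that $M$ is closed under $j^n(\kappa)$-sequences.

Such statements are among the generic large cardinal axioms proposed by Foreman ([4], [6]; see [2] for a critical discussion). They are easily forced from an $n$-huge cardinal. Our problem is the converse. Suppose we specify only where $j$ sends the ordinals, how closed $M$ is, and what the poset is. Does generic $n$-hugeness then have the consistency strength of an $n$-huge cardinal?

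For measurability, Solovay showed that a cardinal $\kappa$ carrying a nontrivial $\kappa$-complete $\kappa$-saturated ideal is measurable in an inner model [14]. Higher up, generic large cardinals are often far weaker than the originals:

- A saturated ideal on $\aleph_1$ makes $\aleph_1$ generically almost huge, but is equiconsistent with one Woodin cardinal (Shelah; Jensen and Steel [10]).
- Generic extendibility of $\aleph_1$ does not imply that $0^\#$ exists (Usuba [18]).
- Generic supercompactness of $\aleph_1$, witnessed by dense ideals, is consistent relative to a Woodin limit of Woodin cardinals (Mohammadpour and Sargsyan [13]).

We know of two earlier ways to recover huge cardinals from generic embeddings. Foreman [5] does so for *decisive* ideals. Decisiveness requires, roughly, that the action of $j$ on the ideal and on a well-ordered set in its dual filter be independent of the generic filter. Fuchino and Usuba [7] prove that a tightly generic hyperhuge cardinal is hyperhuge in the least ground of the universe. They need embeddings with arbitrarily high closure, added by posets of size at most $j(\kappa)$. Neither result applies to an ideal of which only the saturation is known. For such an ideal, the only lower bounds we are aware of come from core model theory and lie below a superstrong cardinal.

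We use the following idea of [7]. The universe $V$ is itself a ground from the point of view of $M$. Hence $j$ maps the intersection of all suitable grounds into $V$, and Solovay's argument with a stationary partition recovers $j$ on the ordinals from that image. With a single embedding, $M$ sees $V$ only up to the power set of $j^n(\kappa)$, so the grounds must be replaced by local objects.

After fixing definitions in Section 2, we study these *local grounds* in Section 3. In Section 4 we show that $j$ extends each local ground to the next level and that their intersection encodes $j$ on the ordinals up to $j^n(\kappa)$ (Theorem 4.2). In Section 5 a finite iteration gives a model which $j$ end-extends, and from it we build an inner model with an $n$-huge cardinal (Theorem 5.3).

Section 6 contains the resulting equiconsistencies. For inaccessible targets and the Levy collapse, they answer the problem at every $\aleph_{m+1}$ and every $n\ge2$ (Corollary 6.2). For $\kappa$-saturated ideals with inaccessible target they answer it for every $n\ge1$ (Corollary 6.3). We do not settle the case in which $n=1$ and $\kappa$ is a successor cardinal.

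No inner model theory is needed to read the proofs. Unexplained notions are as in [9] and [11], and "inaccessible" means strongly inaccessible.

## 2. Generic $n$-hugeness and saturation

For $n\ge1$ and regular uncountable cardinals $\lambda_0<\dots<\lambda_n$, let

(2.1) $Z=\{x\subseteq\lambda_n : x\cap\lambda_0\in\lambda_0 \text{ and } \operatorname{otp}(x\cap\lambda_{i+1})=\lambda_i \text{ for all } i<n\}$.

A proper ideal on $Z$ is *of $n$-huge type* if it is normal, fine and $\lambda_0$-complete. We call $\lambda_0$ its *critical point* and $\lambda_1$ its *target*. A cardinal is $n$-huge if and only if it is the critical point of a prime ideal of $n$-huge type ([11], Theorem 24.8).

We say that $\kappa$ is *generically $n$-huge by $\mathbb P$ with target $\lambda$* if, for $(V,\mathbb P)$-generic $G$, there are classes $j$ and $M$ definable in $V[G]$ such that, with $\lambda_i=j^i(\kappa)$,

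(2.2) $M$ is transitive, $j:V\to M$ is elementary with critical point $\kappa$, and $j(\kappa)=\lambda$;

(2.3) ${}^{\lambda_n}M\cap V[G]\subseteq M$.

**Lemma 2.1** (see [6], Section 2). *If $I$ is a $\lambda_n^+$-saturated ideal of $n$-huge type on $Z$, then the generic ultrapower by $\mathcal P(Z)/I$ satisfies (2.2) and (2.3), with $\kappa=\lambda_0$ and $j(\lambda_i)=\lambda_{i+1}$ for $i<n$.* □

Let $\rho$ be regular and uncountable. A poset is *strongly $\rho$-c.c.* if it is $\rho$-c.c. and its generic extensions have the $\rho$-approximation property:

(2.4) if $x\in V[G]$, $x\subseteq V$, and $x\cap a\in V$ for all $a\in V$ with $|a|<\rho$, then $x\in V$.

The notion is due to Usuba [16]. He showed that a $\rho$-c.c. poset satisfies (2.4) exactly when it adds no cofinal branch to a $\rho$-Suslin tree. Eskew [2], [3] has used the approximation property in this way to prove that certain generic hugeness axioms are incompatible.

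**Lemma 2.2** ([16]; see also [2]). *$\mathbb P$ is strongly $\rho$-c.c. if $\mathbb P\times\mathbb P$ is $\rho$-c.c., or if $\mathbb P$ is $\mu$-c.c. for some $\mu<\rho$.* □

Thus $\mathrm{Col}(\mu,{<}\rho)$ is strongly $\rho$-c.c. when $\rho$ is inaccessible and $\mu<\rho$ is regular. If $\rho$ is weakly compact, every $\rho$-c.c. poset is strongly $\rho$-c.c.

We also use the following standard property of $\rho$-c.c. forcing.

(2.5) The statement $\operatorname{cf}(\eta)\ge\rho$ is absolute between $V$ and $V[G]$. For such $\eta$, every club of $\eta$ in $V[G]$ includes a club in $V$.

## 3. Local grounds

Let $\chi$ be a regular uncountable cardinal. Using Gödel's pairing function, we regard subsets of $\chi\times\chi$, and sequences of at most $\chi$ subsets of $\chi$, as subsets of $\chi$. For $H\subseteq\chi\times\chi$ we write $H_\xi=\{\beta:(\xi,\beta)\in H\}$.

For regular uncountable $\rho\le\chi$, a nonempty family $\mathcal W\subseteq\mathcal P(\chi)$ is a *$(\chi,\rho)$-ground* if

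(3.1) $\mathcal P(\chi)\cap L[A,B]\subseteq\mathcal W$ for all $A,B\in\mathcal W$;

(3.2) for every $f:\chi\to\chi$ there is $H\in\mathcal W$ with $f(\xi)\in H_\xi$ and $|H_\xi|<\rho$ for all $\xi<\chi$;

(3.3) if $B\subseteq\chi$ and $B\cap a\in\mathcal W$ for all $a\in\mathcal W$ with $|a|<\rho$, then $B\in\mathcal W$.

Conditions (3.2) and (3.3) are local forms of the covering property of Bukovský [1] and the approximation property of Hamkins [8]. We do not require $\mathcal W$ to come from an inner model.

The notion depends only on $\mathcal P(\chi)$. A $(\chi,\rho)$-ground is a $(\chi,\rho')$-ground for every regular $\rho'$ with $\rho\le\rho'\le\chi$. Property (3.1) passes to intersections.

Part (1) of the next lemma is the chain argument of Usuba [17]. Part (2) is the uniqueness argument of Hamkins and Laver [12].

**Lemma 3.1.** (1) *Suppose that $\nu$ is regular, $\rho\le\nu<\chi$, and $\mathcal G$ is a nonempty set of at most $\nu$ many $(\chi,\rho)$-grounds. Then for every $f:\chi\to\chi$ there is $H\in\bigcap\mathcal G$ with $f(\xi)\in H_\xi$ and $|H_\xi|\le\nu$ for all $\xi<\chi$.*

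(2) *If $\rho<\chi$, then a $(\chi,\rho)$-ground is determined by its intersection with $\mathcal P(\rho^+)$.*

**Proof.** (1): Suppose that $F\subseteq\chi\times\chi$ has nonempty sections of size $\le\nu$. Enumerate them by a function on $\chi\times\nu$ and apply (3.2). This shows that each $\mathcal W\in\mathcal G$ contains a superset of $F$ with sections of size $\le\nu$.

Hence there is an increasing sequence $\langle H^\zeta:\zeta<\nu\rangle$ of supersets of $f$, with sections of size $\le\nu$, which visits each $\mathcal W\in\mathcal G$ cofinally often. Let $H$ be its union. If $a\in\mathcal W$ and $|a|<\rho$, then $H\cap a=H^\zeta\cap a$ for all large $\zeta$, so $H\cap a\in\mathcal W$. By (3.3), $H\in\mathcal W$.

(2): Suppose that $\mathcal W_0$ and $\mathcal W_1$ agree on $\mathcal P(\rho^+)$. Let $B\in\mathcal W_0$, and let $a\in\mathcal W_1$ with $|a|<\rho$. Applying (1) with $\nu=\rho$ to an enumeration of $a$, we find $y\in\mathcal W_0\cap\mathcal W_1$ with $a\subseteq y$ and $|y|\le\rho$.

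The image of $B\cap y$ under the transitive collapse of $y$ is a subset of $\rho^+$ in $\mathcal W_0$, and hence in $\mathcal W_1$. So $B\cap y$ and $B\cap a$ belong to $\mathcal W_1$. By (3.3), $B\in\mathcal W_1$. The other inclusion is symmetric. □ (Lemma 3.1)

A *ladder* to $\xi$ is a cofinal subset of $\xi$ of order type $\omega$. A *ladder system* on $E$ is a sequence $\vec c=\langle c_\eta:\eta\in E\rangle$ in which $c_\eta$ is a ladder to $\eta$. We write $c_\eta(m)$ for the $m$-th element of $c_\eta$. For a sequence $S=\langle S_\beta:\beta<\chi\rangle$ of subsets of $\chi$, let

(3.4) $\Phi_\rho(S)=\{(\eta,\beta):\beta<\eta<\chi,\ \operatorname{cf}(\eta)\ge\rho,\ S_\beta\cap\eta\text{ is stationary in }\eta\}$.

**Lemma 3.2.** *Let $\mathcal W$ be a $(\chi,\rho)$-ground.*

(1) *If $S\in\mathcal W$, then $\Phi_\rho(S)$ and $\{\beta:S_\beta\text{ is stationary in }\chi\}$ belong to $\mathcal W$.*

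(2) *Suppose that $\mathcal W$ contains a ladder system $\vec c$ on $E$. Let $\mu$ be regular with $\rho\le\mu<\chi$, and let $d:\mu\to\chi$ be strictly increasing and continuous. Then for club many $\xi<\mu$, if $d(\xi)\in E$, then $\mathcal W$ contains a ladder to $\xi$.*

**Proof.** (1): For each limit $\eta<\chi$ of cofinality $<\rho$, fix a cofinal function $g:\operatorname{cf}(\eta)\to\eta$. For each $\eta\le\chi$ of cofinality $\ge\rho$ and each $\beta$ such that $S_\beta\cap\eta$ is nonstationary, fix a club $C\subseteq\eta$ disjoint from $S_\beta$, and let $g(\xi)=\min(C\setminus(\xi+1))$ for $\xi<\eta$.

Code all these functions into one and apply (3.2). We obtain $H\in\mathcal W$ such that, for each of these $g$, the model $L[H]$ contains a function $\hat g$ on the same domain with $g(\xi)\in\hat g(\xi)\subseteq\eta$ and $|\hat g(\xi)|<\rho$.

In the first case, the union of the values of $\hat g$ is cofinal in $\eta$ and has order type $<\rho$. In the second case, the nonzero limit ordinals closed under $\hat g$ form a club included in $C$. Small cofinality and nonstationarity are also upward absolute. Thus $L[S,H]$ computes both sets correctly, and (3.1) applies.

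(2): Let $\eta=\sup d''\mu$. Take $H\in\mathcal W$ as in (3.2) for $d$, and let $u(\xi)=\sup(H_\xi\cap\eta)$. Since $\operatorname{cf}(\eta)=\mu\ge\rho$, we have $d(\xi)\le u(\xi)<\eta$. So the set $C$ of limit $\xi<\mu$ with $u''\xi\subseteq d(\xi)$ is a club.

Suppose that $\xi$ is a limit point of $C$ and $d(\xi)\in E$. Let $\zeta_m$ be the least $\zeta$ with $u(\zeta)\ge c_{d(\xi)}(m)$. By continuity of $d$, $\zeta_m<\xi$. If $\xi'\in C\cap\xi$, then $u''\xi'\subseteq d(\xi')<d(\xi)$, so $\zeta_m\ge\xi'$ for all large $m$. Hence $\{\zeta_m:m<\omega\}$ is a ladder to $\xi$, and it belongs to $L[H,\vec c\,]$. □ (Lemma 3.2)

A *Solovay pair* on $\chi$ is a pair $(\vec c,S)$ such that $\vec c$ is a ladder system on some $E\subseteq\chi$ and $S=\langle S_\beta:\beta<\chi\rangle$ is a sequence of pairwise disjoint stationary subsets of $E$.

**Lemma 3.3.** *Suppose that $\chi$ is a regular limit cardinal, $\rho<\chi$, and $\mathcal G$ is a nonempty set of fewer than $\chi$ many $(\chi,\rho)$-grounds. Then $\mathcal R=\bigcap\mathcal G$ contains a Solovay pair on $\chi$.*

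**Proof.** Fix a regular $\nu<\chi$ with $\nu\ge\rho,|\mathcal G|$.

Let $C\subseteq\chi$ be a club. Apply Lemma 3.1(1) to $\xi\mapsto\min(C\setminus(\xi+1))$ and take the closure points of the resulting set. This gives a club $C'\subseteq C$ in $\mathcal R$. The first $\omega$ points of $C'$ form a ladder in $\mathcal R$ to a point of $C$. Therefore
$$E_0=\{\eta<\chi:\mathcal R\text{ contains a ladder to }\eta\}$$
is stationary. Choose such a ladder $b_\eta\in\mathcal R$ for each $\eta\in E_0$.

By Lemma 3.1(1) again, there is $H\in\mathcal R$ such that $H_\eta\subseteq\eta$ and $|H_\eta|\le\nu$ for all $\eta$, and $b_\eta\subseteq H_\eta$ for $\eta\in E_0$. Since $\nu^+<\chi$, there is $\tau$ for which
$$E=\{\eta<\chi:H_\eta\text{ is cofinal in }\eta\text{ and has order type }\tau\}$$
meets $E_0$ in a stationary set.

Fix $\eta_0\in E\cap E_0$. The positions of the elements of $b_{\eta_0}$ in $H_{\eta_0}$ form a ladder $s\in\mathcal R$ to $\tau$. For $\eta\in E$, let $c_\eta$ consist of the elements of $H_\eta$ at the positions in $s$. Then $\vec c\in\mathcal R$ is a ladder system on $E$.

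There is $m$ such that $\{\eta\in E:c_\eta(m)\ge\beta\}$ is stationary for every $\beta<\chi$. Otherwise, by intersecting countably many clubs, we would find $\eta\in E$ with $c_\eta$ bounded in $\eta$. By Fodor's lemma, $T_\beta=\{\eta\in E:c_\eta(m)=\beta\}$ is stationary for unboundedly many $\beta$.

The set of these $\beta$ belongs to $\mathcal R$ by Lemma 3.2(1). Let $S$ list the corresponding sets $T_\beta$ in increasing order of $\beta$. Then $(\vec c,S)\in\mathcal R$ is as required. □ (Lemma 3.3)

## 4. Local mantle of a generically $n$-huge cardinal

In this section and the next we fix $\mathbb P$, $G$, $j$ and $M$ satisfying (2.2) and (2.3), and we assume

(4.1) $\lambda=j(\kappa)$ is inaccessible in $V$, $\mathbb P$ is strongly $\lambda$-c.c., and, if $n=1$, $\mathbb P$ is $\kappa$-c.c.

We write $\bar\theta=\lambda_{n-1}$ and $\theta=\lambda_n=j(\bar\theta)$. In all cases $\mathbb P$ is $\bar\theta$-c.c.

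If $i<n$ and $\lambda_i$ is inaccessible in $V$, then $\lambda_{i+1}$ is inaccessible in $M$. By (2.3) it is then inaccessible in $V[G]$, and hence in $V$. So $\lambda_1,\dots,\lambda_n$ are inaccessible in $V$, and $j(\theta)$ is inaccessible in $M$. In $V[G]$, the cardinal $\bar\theta$ is regular and $\theta$ is a regular limit cardinal.

For $\xi\le\theta$, let $e(\xi)=\sup\{j(\zeta)+1:\zeta<\xi\}$. The function $e$ belongs to $M$ and is strictly increasing and continuous. If $\operatorname{cf}^V(\xi)=\omega$, then $e(\xi)=j(\xi)$. Also $e(\bar\theta)<\theta$ and $e(\theta)<j(\theta)$.

The next lemma is Solovay's argument [15], which Woodin also used for weak extender models [19]. Since $\mathbb P$ may create new ordinals of countable cofinality, the additional hypothesis (4.2) is needed. The same issue is dealt with in [7], Section 5.

**Lemma 4.1.** *Let $\chi\in\{\bar\theta,\theta\}$. In $V$, let $(\vec c,S)$ be a Solovay pair on $\chi$, with $E=\operatorname{dom}\vec c$. Suppose that, in $V[G]$,*

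(4.2) *for club many $\xi<\chi$, if $e(\xi)\in j(E)$, then $\operatorname{cf}^V(\xi)=\omega$.*

*Then, both in $M$ and in $V[G]$,*
$$j''\chi=\{\beta<j(\chi):j(S)_\beta\cap e(\chi)\text{ is stationary in }e(\chi)\}.$$

**Proof.** In either model, $j(S)_\beta\cap e(\chi)$ is stationary if and only if
$$Y_\beta=\{\xi<\chi:e(\xi)\in j(S)_\beta\}$$
is stationary in $\chi$. The two models agree about the latter by (2.3).

If $\beta=j(\alpha)$, then $Y_\beta\supseteq S_\alpha$, and $S_\alpha$ remains stationary by (2.5).

Conversely, suppose that $Y_\beta$ is stationary. By (4.2) there is $\xi\in Y_\beta$ with $\operatorname{cf}^V(\xi)=\omega$. Then $j(\xi)=e(\xi)\in j(S)_\beta$. By elementarity, $\xi\in S_\alpha$ for some $\alpha$. Thus $j(\xi)\in j(S)_{j(\alpha)}$, and $\beta=j(\alpha)$ by disjointness. □ (Lemma 4.1)

In $V$, define $\mathcal G$ as follows.

(4.3) If $n\ge2$, $\mathcal G$ is the set of all $(\bar\theta,\kappa)$-grounds. If $n=1$, $\mathcal G$ is the set of all families which are $(\kappa,\rho)$-grounds for some regular uncountable $\rho<\kappa$.

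In both cases the members of $\mathcal G$ are $(\bar\theta,\kappa)$-grounds. We call $\mathcal R=\bigcap\mathcal G$ the *local mantle*. In $V[G]$, let

(4.4) $\mathcal R^*=\mathcal P(\theta)^V\cap\bigcap_{\mathcal W\in\mathcal G}j(\mathcal W)$.

**Theorem 4.2.** (1) $j(\mathcal R)\subseteq\mathcal R^*\subseteq V$.

(2) $\mathcal R^*\cap\mathcal P(\bar\theta)=\mathcal R$.

(3) *There is $A\in\mathcal R^*$ such that $A_\eta\subseteq\eta$ for all $\eta<\theta$, and $j(A)_{e(\theta)}=j''\theta$.*

**Proof.** We first check that $M$ counts $V$ among its local grounds.

**Claim 4.2.1.** *$\mathcal P(\theta)^V\in j(\mathcal G)$. Moreover, for each $\mathcal W\in\mathcal G$, the family $j(\mathcal W)$ is a $(\theta,\bar\theta)$-ground in $V[G]$.*

⊢ The set $V_\theta$ of $V$ is transitive and has size $\theta$, so it belongs to $M$. By (2.4), $\mathcal P(\theta)^V$ consists of those subsets of $\theta$ in $V[G]$ whose proper initial segments all lie in this set. As $M$ and $V[G]$ have the same subsets of $\theta$, we get $\mathcal P(\theta)^V\in M$. For the same reason, the two models agree on whether a family in $M$ is a $(\theta,\rho)$-ground.

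If $n\ge2$, then $\mathcal P(\theta)^V$ is a $(\theta,\lambda)$-ground by the strong $\lambda$-c.c. If $n=1$, it is a $(\lambda,\kappa^+)$-ground by Lemma 2.2, and $\kappa^+<\lambda$. In both cases it belongs to $j(\mathcal G)$.

For $\mathcal W\in\mathcal G$, the family $j(\mathcal W)$ is a $(\theta,\rho)$-ground, where $\rho=\lambda\le\bar\theta$ if $n\ge2$, and $\rho<\kappa=\bar\theta$ if $n=1$. ⊣ (Claim 4.2.1)

In particular $\mathcal G\ne\emptyset$. Since $j(\mathcal R)=\bigcap j(\mathcal G)$, part (1) follows.

**Claim 4.2.2.** *$\mathcal W\subseteq j(\mathcal W)$ for every $\mathcal W\in\mathcal G$.*

⊢ For $B\in\mathcal W$ we have $B=\{\xi<\bar\theta:j(\xi)\in j(B)\}$. So it is enough to show that $j''\bar\theta\in j(\mathcal W)$. This is trivial if $n=1$, because then $j''\bar\theta=\kappa$.

Suppose that $n\ge2$. By Lemma 3.1(2), $|\mathcal G|\le2^{2^{\kappa^+}}<\lambda\le\bar\theta$ in $V$. By Lemma 3.3, $\mathcal R$ contains a Solovay pair $(\vec c,S)$ on $\bar\theta$.

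By (1), $j(\vec c\,)\in\mathcal P(\theta)^V$. In $V[G]$, apply Lemma 3.2(2) to the $(\theta,\lambda)$-ground $\mathcal P(\theta)^V$, the ladder system $j(\vec c\,)$ and the function $e\restriction\bar\theta$. This yields (4.2) for $\chi=\bar\theta$.

By Lemma 4.1, $j''\bar\theta$ is the section of $\Phi_{\bar\theta}(j(S))$ at $e(\bar\theta)$. Since $j(S)\in j(\mathcal W)$, Lemma 3.2(1) gives $j''\bar\theta\in j(\mathcal W)$. ⊣ (Claim 4.2.2)

**Claim 4.2.3.** *$j(\mathcal W)\cap\mathcal P(\bar\theta)^V=\mathcal W$ for every $\mathcal W\in\mathcal G$.*

⊢ The inclusion $\supseteq$ is Claim 4.2.2. Suppose that $B\in j(\mathcal W)\cap\mathcal P(\bar\theta)^V$. Let $a\in\mathcal W$ with $|a|^V<\kappa$, and let $b$ be the image of $B\cap a$ under the transitive collapse of $a$.

We have $a\in j(\mathcal W)$ by Claim 4.2.2, so $b\in j(\mathcal W)$. Also $b$ is a bounded subset of $\kappa$ in $V$, so $j(b)=b$. By elementarity $b\in\mathcal W$, and hence $B\cap a\in\mathcal W$. Now (3.3) gives $B\in\mathcal W$. ⊣ (Claim 4.2.3)

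This proves (2).

For (3), consider in $V[G]$ the families $\mathcal P(\theta)^V$ and $j(\mathcal W)$ for $\mathcal W\in\mathcal G$. They are $(\theta,\bar\theta^+)$-grounds, and there are at most $(2^{2^{\bar\theta}})^V<\theta$ of them. By Lemma 3.3, $\mathcal R^*$ contains a Solovay pair $(\vec c,S)$ on $\theta$. It is also a Solovay pair in $V$. Let $E=\operatorname{dom}\vec c$.

Let $A=\Phi_{\bar\theta}(S)$. By (2.5), this set is the same in $V$ and in $V[G]$. By Claim 4.2.1 and Lemma 3.2(1), it belongs to each $j(\mathcal W)$. Thus $A\in\mathcal R^*$.

It remains to verify (4.2) for $\chi=\theta$. We get this by applying $j$ to the following statement.

**Claim 4.2.4.** *The following holds in $V$. Let $\mathcal W\in\mathcal G$, and let $d:\bar\theta\to\theta$ be strictly increasing and continuous. Then for club many $\xi<\bar\theta$, if $d(\xi)\in E$, then $\mathcal W$ contains a ladder to $\xi$.*

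⊢ Apply Lemma 3.2(2) in $V[G]$ to $j(\mathcal W)$, $\vec c$ and $d$. By (2.5), the resulting club includes a club $C\in V$ of limit ordinals.

Suppose that $\xi\in C$ and $d(\xi)\in E$. Then $j(\mathcal W)$ contains a ladder to $\xi$. Also $\operatorname{cf}^V(\xi)=\omega$, since $d,\vec c\in V$. By (3.2), there is $a\in\mathcal W$ which is cofinal in $\xi$ and has order type $\tau<\kappa$.

By Claim 4.2.2, $a\in j(\mathcal W)$. Hence $j(\mathcal W)$ contains a ladder to $\tau$. As $j(\tau)=\tau$, elementarity shows that $\mathcal W$ contains a ladder to $\tau$. Using $a$, we see that $\mathcal W$ contains a ladder to $\xi$. ⊣ (Claim 4.2.4)

By elementarity, Claim 4.2.4 holds in $M$ for $j(\mathcal G)$, $\theta$, $j(\theta)$ and $j(E)$. Apply it there to $\mathcal P(\theta)^V\in j(\mathcal G)$ and $d=e\restriction\theta$. We find that, for club many $\xi<\theta$, if $e(\xi)\in j(E)$, then $V$ contains a ladder to $\xi$. This is (4.2).

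In $M$ we have $j(A)=\Phi_\theta(j(S))$ and $\operatorname{cf}(e(\theta))=\theta$. So $j(A)_{e(\theta)}=j''\theta$ by Lemma 4.1. □ (Theorem 4.2)

## 5. The inner model with an $n$-huge cardinal

Fix $A$ as in Theorem 4.2(3). We have not shown that $\mathcal R^*$ is the power set of $\theta$ in any model of ZFC. We therefore look inside it for a single set which generates a model end-extended by $j$.

**Lemma 5.1.** *There is $B\subseteq\theta$ in $V$ such that*

(5.1) *$L[B]$ and $L[j(B)]$ have the same bounded subsets of $\theta$;*

(5.2) *all proper initial segments of $A$ belong to $L[B]$, and $j\restriction\theta\in L[j(B)]$.*

**Proof.** By Theorem 4.2(1), $M$ satisfies $|j(\mathcal R)\cap\mathcal P(\xi)|<\theta$ for all $\xi<\theta$. By elementarity, $V$ satisfies

(5.3) $|\mathcal R\cap\mathcal P(\xi)|<\bar\theta$ for all $\xi<\bar\theta$.

We define $B_k\in\mathcal R^*$ by recursion, starting with $B_0=A$. Given $B_k$, all subsets of $\bar\theta$ in $L[B_k]$ belong to $\mathcal R$, by Theorem 4.2(2). By (5.3), there is $\bar B_k\subseteq\bar\theta$ in $L[B_k]$ which codes an enumeration of all bounded subsets of $\bar\theta$ in $L[B_k]$. Let $B_{k+1}=j(\bar B_k)$. Since $\bar B_k\in\mathcal R$, Theorem 4.2(1) gives $B_{k+1}\in\mathcal R^*$.

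Let $\mathcal B_k\in V$ be the set of bounded subsets of $\theta$ in $L[B_k]$. The models $L[\bar B_k]$ and $L[B_k]$ have the same bounded subsets of $\bar\theta$. Applying $j$, we get

(5.4) $\mathcal B_{k+1}=\{x\in j(\mathcal B_k):x\text{ is a bounded subset of }\theta\}$.

We show by induction on $k\le n$ that $\mathcal B_k$ and $\mathcal B_{k+1}$ contain the same bounded subsets of $\lambda_k$. For $k=0$ this follows from (5.4), since $j$ fixes the bounded subsets of $\kappa$ in $V$. Suppose it holds for $k<n$. Then $j(\mathcal B_k)$ and $j(\mathcal B_{k+1})$ contain the same bounded subsets of $\lambda_{k+1}\le\theta$. By (5.4), so do $\mathcal B_{k+1}$ and $\mathcal B_{k+2}$.

Thus $\mathcal B_n=\mathcal B_{n+1}$, and $B=B_n$ satisfies (5.1).

Finally, $B_0$ satisfies the first half of (5.2). Suppose that $B_k$ does. Then all proper initial segments of $j(A)$ lie in $L[j(B_k)]$. Hence so do $j''\theta=j(A)_{e(\theta)}$ and $j\restriction\theta$. For $x\in\mathcal B_k$, it follows that $x=\{\xi<\theta:j(\xi)\in j(x)\}\in L[j(B_k)]$. So $\mathcal B_k\subseteq\mathcal B_{k+1}$. By induction, every $B_k$ satisfies (5.2). □ (Lemma 5.1)

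Fix such a $B$, and let $N=L[j(B)]$. We say that an inner model $W$ has *$\nu$-cover and $\nu$-approximation at $\gamma$* if

(5.5) every $a\subseteq\gamma$ with $|a|<\nu$ is included in some $b\in W$ with $b\subseteq\gamma$ and $|b|<\nu$;

(5.6) if $x\subseteq\gamma$, and $x\cap b\in W$ for all $b\in W$ with $b\subseteq\gamma$ and $|b|<\nu$, then $x\in W$.

**Lemma 5.2.** *In $M$, the model $N$ has $\theta$-cover and $\theta$-approximation at every $\gamma<j(\theta)$.*

**Proof.** We prove the following by induction on $k$, for $1\le k\le n$.

(5.7) In $V$, $L[B]$ has $\lambda_{k-1}$-cover and $\lambda_{k-1}$-approximation at every $\gamma<\lambda_k$.

Let $k=1$ and $\gamma<\lambda$. By (5.2), $j''\gamma\in N$, and this set has size $<\lambda=j(\kappa)$ in $M$.

If $a\subseteq\gamma$ and $|a|<\kappa$, then $j(a)=j''a\subseteq j''\gamma$. So (5.5) follows by elementarity.

If $x$ satisfies the hypothesis of (5.6), then $j''x=j(x)\cap j''\gamma\in N$ by elementarity. Hence $x\in N$ by (5.2), and $x\in L[B]$ by (5.1).

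Now assume (5.7) for $k$. By elementarity, in $M$, the model $N$ has $\lambda_k$-cover and $\lambda_k$-approximation at every $\gamma<\lambda_{k+1}$. For $k=n$ this is the lemma.

Suppose that $k<n$ and $\gamma<\lambda_{k+1}$. Then $\mathcal P(\gamma)^V\subseteq M$, and $N$ and $L[B]$ have the same subsets of $\gamma$ by (5.1). In both $V$ and $M$, a set of ordinals has size $<\lambda_k$ exactly when it has order type $<\lambda_k$. This gives (5.7) for $k+1$. □ (Lemma 5.2)

**Theorem 5.3.** *Suppose that $n\ge1$ and that $\kappa$ is generically $n$-huge by $\mathbb P$ with inaccessible target $\lambda$. Suppose that $\mathbb P$ is strongly $\lambda$-c.c. and, if $n=1$, also $\kappa$-c.c. Then there are $A,D\in V$ such that $\kappa$ is $n$-huge with target $\lambda$ in $L[A,D]$.*

**Proof.** We keep the notation above, and write $\eta^*=e(\theta)$. In $V[G]$, let
$$\mathcal N=\{C\subseteq\theta:C\cap\xi\in L[B]\text{ for all }\xi<\theta\}.$$
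By (2.4), $\mathcal N\subseteq V$, and therefore $\mathcal N\in V$. By elementarity,

(5.8) if $C\in\mathcal N$, then all proper initial segments of $j(C)$ belong to $N$.

By (5.8) and (5.2), $\mathcal N\subseteq N$. Together with (5.1), this gives $\mathcal N=\mathcal P(\theta)\cap N$. Note that $A\in\mathcal N$. Let
$$D=\{C\in\mathcal N:\eta^*\in j(C)\}.$$

Since $j(\theta)$ is inaccessible in $M$, the model $N$ contains a bijection between $\mathcal N$ and an ordinal below $j(\theta)$. So the cover and approximation properties of Lemma 5.2 apply to subsets of $\mathcal N$ in $M$. In the claims below, sizes are computed in $V[G]$. For the sets concerned this agrees with $M$, by (2.3).

**Claim 5.3.1.** *If $z\in N$, $z\subseteq\mathcal N$ and $|z|<\theta$, then $D\cap z\in N\cap V$.*

⊢ In $N$, enumerate $z$ as $\langle C_i:i<\tau\rangle$ with $\tau<\theta$. Then $C=\{(i,\xi):\xi\in C_i\}$ belongs to $\mathcal N$, and
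$$C_i\in D\iff(j(i),\eta^*)\in j(C).$$
The right side refers only to $j\restriction\theta$ and a proper initial segment of $j(C)$. By (5.2) and (5.8), $J=\{i<\tau:C_i\in D\}\in N$. So both $C$ and $J$ belong to $\mathcal N\subseteq N\cap V$, and $D\cap z$ is computed from them. ⊣ (Claim 5.3.1)

**Claim 5.3.2.** $D\in V$.

⊢ Let $a\in V$ with $|a|<\lambda$. By Lemma 5.2, $a\cap\mathcal N$ is included in some $z$ as in Claim 5.3.1. Then $D\cap a=(D\cap z)\cap a\in V$. Now apply (2.4). ⊣ (Claim 5.3.2)

**Claim 5.3.3.** *If $x\subseteq\mathcal N$ and $|x|\le\theta$, then there is $y$ with $x\subseteq y\subseteq\mathcal N$ and $D\cap y\in N$.*

⊢ We have $x\in M$. Using $\theta$-cover in $M$, build an increasing sequence $\langle y_\xi:\xi<\theta\rangle$ of subsets of $\mathcal N$, each in $N$ and of size $<\theta$, whose union $y$ includes $x$. By (2.3), $D\cap y\in M$.

Suppose that $z\in N$, $z\subseteq\mathcal N$ and $|z|<\theta$. Then $y\cap z=y_\xi\cap z$ for some $\xi$. So $(D\cap y)\cap z=D\cap(y_\xi\cap z)\in N$ by Claim 5.3.1. By $\theta$-approximation, $D\cap y\in N$. ⊣ (Claim 5.3.3)

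Let $K=L[A,D]$. By Claim 5.3.2, $K$ is an inner model of $V$.

**Claim 5.3.4.** $\mathcal P(\theta)\cap K\subseteq\mathcal N$.

⊢ Suppose that $C\subseteq\theta$ and $C\in L_\gamma[A,D]$, where $\gamma>\theta$ is a limit ordinal. Take an elementary substructure $Y$ of $L_\gamma[A,D]$, with predicates for $A$ and $D$, such that $\theta\cup\{\theta,C\}\subseteq Y$ and $|Y|=\theta$.

The transitive collapse of $Y$ fixes every subset of $\theta$ in $Y$. By condensation, its image is $P=L_{\bar\gamma}[A,D\cap Y]$ for some $\bar\gamma$. Moreover $P\cap\mathcal P(\theta)=Y\cap\mathcal P(\theta)$.

Apply Claim 5.3.3 to $x=Y\cap\mathcal N$ and obtain $y$. Since $D\subseteq\mathcal N$, the predicates $D\cap y$ and $D\cap Y$ have the same intersection with $P$. By induction on the levels, $P=L_{\bar\gamma}[A,D\cap y]$. Both $A$ and $D\cap y$ belong to $N$. Hence $C\in P\subseteq N$. ⊣ (Claim 5.3.4)

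By Claim 5.3.4, $D\cap K$ is an ultrafilter on $\mathcal P(\theta)^K$, and it belongs to $K$. In $K$, define
$$U=\{Y\subseteq\mathcal P(\theta):\{\eta<\theta:A_\eta\in Y\}\in D\}.$$
Since $K\subseteq V$ and $j(A)_{\eta^*}=j''\theta$, for $Y\subseteq\mathcal P(\theta)$ in $K$ we have
$$Y\in U\iff j''\theta\in j(Y).$$

It follows that $U$ is a fine $\kappa$-complete ultrafilter in $K$. Suppose that $f\in K$ and $f(x)\in x$ for $U$-almost all $x$. Then $j(f)(j''\theta)=j(\beta)$ for some $\beta<\theta$, so $f$ has the value $\beta$ almost everywhere. Thus $U$ is normal.

Finally, $j''\theta\cap j(\kappa)=\kappa$, and $\operatorname{otp}(j''\theta\cap j(\lambda_{i+1}))=\lambda_{i+1}=j(\lambda_i)$ for $i<n$. So $U$ concentrates on the set (2.1), as computed in $K$. Therefore $\kappa$ is $n$-huge with target $\lambda$ in $K$. □ (Theorem 5.3)

In contrast with the theorem of Fuchino and Usuba, the size of $\mathbb P$ is not restricted here, and one embedding suffices. On the other hand, we do not claim that $L[A,D]$ is a ground of $V$.

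The form of the model, a constructible closure of a well-ordered family of sets and a filter, is the same as in Foreman's work [5]. Theorem 4.2 and Lemma 5.1 take the place of his assumption of decisiveness.

## 6. Consistency strength of saturated ideals of huge type

The upper bounds are well known (see [14], and the Duality Theorem in [6]). We recall the argument.

**Proposition 6.1.** *Suppose that $\kappa$ is $n$-huge with target $\lambda$.*

(1) *Let $\mu<\kappa$ be regular. After forcing with $\mathrm{Col}(\mu,{<}\kappa)$, there is an ideal of $n$-huge type with critical point $\kappa=\mu^+$ and target $\lambda$ whose quotient is forcing equivalent to $\mathrm{Col}(\mu,{<}\lambda)$.*

(2) *After adding $\kappa$ random reals, $\kappa=2^{\aleph_0}$, and there is a $\kappa$-additive probability measure on all subsets of the set (2.1) whose null ideal is of $n$-huge type with critical point $\kappa$ and target $\lambda$.*

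*In both extensions $\lambda$ is weakly compact.*

**Proof.** Let $j:V\to M$ be the ultrapower by an ultrafilter witnessing that $\kappa$ is $n$-huge with target $\lambda$, and let $\theta=j^n(\kappa)$. Let $\mathbb Q$ be the poset in question, and let $g$ be $\mathbb Q$-generic. After forcing with $j(\mathbb Q)/g$, the embedding $j$ extends to $V[g]$.

In $V[g]$, send each $Y\subseteq Z$ to the Boolean value $\iota(Y)$ of the statement $j''\theta\in j(Y)$. The kernel of $\iota$ is an ideal of $n$-huge type. The range of $\iota$ is dense, because a condition $j(f)(j''\theta)$ is the value of $\iota$ at $\{x\in Z^V:f(x)\in g\}$.

In (1), $j(\mathbb Q)/g$ is forcing equivalent to $\mathrm{Col}(\mu,{<}\lambda)$. In (2) it is a measure algebra, and we compose $\iota$ with its measure.

Finally, $\lambda$ is weakly compact in $M$, and hence in $V$. This is preserved by $\mathbb Q$, since $|\mathbb Q|=\kappa<\lambda$. □ (Proposition 6.1)

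Lemmas 2.1 and 2.2, Theorem 5.3 and Proposition 6.1 give the following two corollaries.

**Corollary 6.2.** *For $n\ge2$ and $m\ge0$, the following theories are equiconsistent.*

(a) *ZFC + "there is an $n$-huge cardinal".*

(b) *ZFC + "there is an ideal of $n$-huge type with critical point $\aleph_{m+1}$ and inaccessible target $\lambda$ whose quotient is forcing equivalent to $\mathrm{Col}(\aleph_m,{<}\lambda)$".*

(c) *ZFC + "there is a $\lambda$-saturated ideal of $n$-huge type with critical point $\aleph_{m+1}$ and weakly compact target $\lambda$".* □

**Corollary 6.3.** *For $n\ge1$, the following theories are equiconsistent.*

(a) *ZFC + "there is an $n$-huge cardinal".*

(b) *ZFC + "there is a $\kappa$-saturated ideal of $n$-huge type with critical point $\kappa$ and inaccessible target".*

(c) *ZFC + "there is a probability measure on all subsets of some set of the form (2.1) whose null ideal is of $n$-huge type, with critical point $2^{\aleph_0}$ and inaccessible target".* □

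For $n=1$, Corollary 6.3 is the analogue for hugeness of Solovay's theorem on real-valued measurable cardinals.

If $\kappa$ is $(n+1)$-huge, then $V_\kappa$ has $n$-huge cardinals ([11], Section 24). Hence, for every $n\ge1$, the theory in Corollary 6.2(b) for $n+1$ proves the consistency of the same theory for $n$. So these generic axioms form a strictly increasing hierarchy in consistency strength, as the conventional ones do.

One case is not covered by our results. Suppose that $n=1$ and that $\mathbb P$ is only strongly $\lambda$-c.c. Then we only know that $\mathcal P(\lambda)^V$ is a $(\lambda,\lambda)$-ground in $M$, and Lemma 3.3, which requires $\rho<\chi$, does not apply. In particular, we leave the following open.

**Problem 6.4.** Suppose that $\lambda$ is inaccessible and that $[\lambda]^{\aleph_1}$ carries a normal, fine, countably complete ideal whose quotient is forcing equivalent to $\mathrm{Col}(\omega,{<}\lambda)$. Is there an inner model with a huge cardinal?
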